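# Counting Labeled Graphs in Every Minor-Closed Class in Polynomial Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every minor-closed class of graphs, the number of labeled $n$-vertex graphs in the class can be computed exactly in time polynomial in $n$. This was previously known for classes of bounded treewidth and for a few classes built from planar graphs. The result covers the graphs embeddable in any fixed surface, apex graphs, and $K_t$-minor-free graphs for every fixed $t$. The main idea is an inclusion–exclusion over partial embeddings, in which the irrelevant-vertex theorem cancels all terms of large treewidth.

## 1 Introduction

How many graphs with vertex set $[n]=\{1,\dots,n\}$ belong to a given class? Polynomial-time answers usually come from a decomposition that describes each graph of the class exactly once. Bodirsky, Gröpl, and Kang [5] used the decomposition into 3-connected components to count planar graphs. Hébert-Johnson, Lokshtanov, and Vigoda [10] found a canonical elimination process with which they counted and sampled chordal graphs. They closed by asking which other classes can be handled in polynomial time, and named among them the classes defined by finitely many forbidden minors.

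We answer the counting question for all such classes.

**Theorem 1.1.** *For every minor-closed class $\mathcal G$ there is a deterministic algorithm that, given $n$ and $m$, computes the number of graphs in $\mathcal G$ with vertex set $[n]$ and $m$ edges in time $n^{O(1)}$.*

To our knowledge this is new even for toroidal graphs, apex graphs, linklessly embeddable graphs, and $K_6$-minor-free graphs. The exponent depends on $\mathcal G$. The algorithm also contains finitely many constants depending on $\mathcal G$, such as lists of excluded minors, for which we only prove existence. Since it uses cancellation, it does not by itself give a sampler.

### 1.1 A Brief Survey on Counting in Minor-Closed Classes

Every proper minor-closed class has at most $c^n n!$ labeled graphs on $n$ vertices, for some constant $c$ [13]. Exact enumeration has been carried out class by class, for instance for series-parallel graphs [4], planar graphs [5], and $K_{3,3}$-minor-free graphs [8]. For graphs of fixed genus the asymptotic number is known [3, 6]. Those proofs discard the graphs whose embeddings have small face-width, which an exact count cannot do.

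The closest earlier result is due to Zou, Wang, Chang, Wang, and Kuželka [23]. They count and sample graphs of bounded treewidth with any monadic second-order property. This covers the minor-closed classes that exclude a planar graph. Theorem 1.1 removes that restriction for counting.

### 1.2 Methods

The structure theorem for excluded minors does not directly give a recurrence. It describes a larger class than $\mathcal G$, and one graph can have exponentially many descriptions.

Our first step is a canonical decomposition. We set aside a few apex vertices and cut off the parts that contain further apices. We then cut off the pieces attached at three or fewer vertices. What remains is a colored hypergraph, called a *frame*, in which every large wall has a large planar part. This step adapts extremal separators [12] and the classical substitution of networks [21, 22].

We do not choose an embedding of a frame. Instead we take a signed sum over all embeddings of all its subsets. Each term tests whether the excluded minors stay absent when the embedded regions are redrawn arbitrarily. If the part that is not embedded is spread over a large wall, then embedding one more vertex in the middle of that wall changes nothing, and the terms cancel in pairs. This rests on the irrelevant-vertex technique and the homogeneous walls of Robertson and Seymour [15] (see also [1]).

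A surviving term is a structure of bounded treewidth with holes, and each hole is filled with a map. We count the maps by Tutte's method [21, 2], and the structures by a variant of the result of [23].

### 1.3 Overview of the Paper

Section 2 lists the tools we use. Section 3 presents the algorithm and proves Theorem 1.1 from two lemmas and a theorem on counting frames. The lemmas are proved in Section 4 and the theorem in Section 5.

## 2 Preliminaries

The class of all graphs is trivial to count, so we fix $t$ with $K_t\notin\mathcal G$. We write $N(X)$ and $N[X]$ for the open and closed neighborhoods of a vertex set.

A *boundaried graph* has a list of distinct *terminals*; its other vertices are *inner*. A *pattern* is a boundaried graph in which some terminals are declared *rigid*. A *model* of a pattern is a minor model in which the branch set of each terminal contains that terminal, and contains nothing else if the terminal is rigid. The *$h$-folio* of a boundaried graph is the set of patterns with at most $h$ inner vertices that have a model in it.

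Suppose a graph is glued from parts that share only terminals. A model in it breaks into models in the parts, none with more inner vertices: a branch set containing several terminals is split into one connected set for each. Hence the $h$-folios of the parts determine the $h$-folio of the whole, also after terminals are deleted or made inner.

Let $\Lambda_p$ be the $p\times p$ grid together with an *apex* adjacent to all its vertices. A *row* of a model of $\Lambda_p$ is the union of the branch sets in a row of the grid, and similarly for columns. The model *lies in* $X$ if some row is contained in $X$. If also $|N(X)|<p$, then every row or column that avoids $N(X)$ is contained in $X$.

We use walls, subwalls, bricks, and perimeters as in [11]. The *compass* of a wall consists of its perimeter $C$ and the component of $G-C$ containing the rest of the wall, with the edges between them. A planar compass can be drawn in a disc bounded by $C$. The bricks then form concentric *rings* around a middle brick. The *center* is the closed disc formed by the middle brick and the next two rings.

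A subwall of $W$ is *flat* if two conditions hold. Its compass contains no other vertex of $W$. Moreover, its compass is a union of *pieces* that are assigned to internally disjoint discs in the plane, each piece meeting the others in at most three vertices on the rim of its disc.

**Theorem 2.1.** *The following hold.*

*(a) [14] Graphs of large enough treewidth contain any given grid as a minor.*

*(b) [17, 19] Graphs with vertex labels from a finite set are well-quasi-ordered by label-preserving minors.*

*(c) [16; 9, Theorem 4.2] There are $z\ge3$ and $p_0$ such that every $K_t$-minor-free graph has a tree decomposition of adhesion at most $z$ in which each torso becomes $\Lambda_{p_0}$-minor-free after deleting at most $z$ vertices.*

*(d) [15, 11] For every $r$ there is $R$ such that every $R$-wall in a $K_t$-minor-free graph has an $r$-subwall that is flat after deleting a set of vertices whose size is bounded in terms of $t$.*

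*(e) [15, 18; see also 1, Section 5] For every $h$ there is $r$ with the following property. If a graph with at most $h$ terminals has an $r$-wall whose compass is planar and contains no terminal, then deleting the vertices in the center does not change the $h$-folio.*

Part (e) is the irrelevant-vertex theorem in its simplest case, without apices or flaps. Rigid terminals reduce to ordinary ones there: a minimal model uses boundedly many edges at a rigid terminal, so we may delete it and make the other ends of those edges terminals.

**Observation 2.2.** *Suppose each entry of a large enough square array is a subset of a fixed finite set. Then some subarray can be divided into $r\times r$ square blocks that all have the same union.*

*Proof.* Divide the array into $r\times r$ blocks. If some block has a smaller union than the array, recurse in that block. ∎

**Lemma 2.3.** *For all $p,r$, every large enough wall $W$ in a $K_t$-minor-free graph has a flat $r$-subwall, or else there is a model of $\Lambda_p$ whose apex is a single vertex and each of whose rows meets $p$ vertical paths of $W$.*

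*Proof.* Take a large subwall that is flat after deleting $Z$, and an array of disjoint subwalls in it. Record for each of them the vertices of $Z$ with a neighbor in its compass. By Observation 2.2, either some compass has no neighbor in $Z$, or one vertex of $Z$ is adjacent to all blocks of a large array. These give the two outcomes. ∎

We use standard facts about counting monadic second-order logic (CMSO) [7]. Logical types of a fixed rank are finite in number and compose under gluing. Definability is preserved backwards along transductions.

Our algorithms perform polynomially many ring operations, and divide only by positive integers of polynomial size. We run them modulo $n^2+1$ primes larger than all these divisors and recover the answer by Chinese remaindering. So we may ignore the size of the numbers.

## 3 Counting labeled graphs with excluded minors

We use four constants: $z$ from Theorem 2.1(c), $s=6z$, a large $w$, and a still larger $h$. The last two are chosen in Section 4.3. We take $h$ larger than $t$, $w^2$, and the excluded minors of $\mathcal G$. The *type* of a boundaried graph is its $h$-folio.

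### 3.1 The frame of a graph

A *hypergraph* has *nodes*, some of which are *fixed*, and *cells*. A *$j$-cell* is incident with $j$ nodes, counted with multiplicity. It is *small* if $j\le3$ and *big* otherwise. For a set $Y$ of 2-cells and 3-cells, $\partial Y$ is the set of nodes incident with $Y$ that are fixed or are incident with a 2-cell or 3-cell outside $Y$.

**Definition 3.1.** For $0\le j\le 3$, a nonempty set $Y$ is a *$j$-flap* if $|\partial Y|=j$ and, when $j=3$,

(i) no 2-cell of $Y$ has both ends in $\partial Y$, and

(ii) every node of $\partial Y$ is incident with a 3-cell of $Y$ or with two cells of $Y$.

A hypergraph is *$j$-reduced* if every isolated node is fixed and, for each $i\le j$, its only $i$-flaps are single $i$-cells. In particular, for $i\le\min(j,1)$ it has no $i$-flaps.

Let $G$ be a graph whose terminals are divided into a set $S$ of at most $s$ *roots* and a set $A$ of at most $z$ *apices*. Put $H=G-A$. Let $O$ be a further graph with terminals $S$, the *context*. A *witness* is a model $M$ of $\Lambda_w$ in $H\cup O$ that lies in $V(H)\setminus S$. Among the sets $X\subseteq V(H)\setminus S$ in which $M$ lies, let $X_M$ minimize $|N_H(X)|$ and, subject to that, $|X|$. The *frame of $G$* is built in two steps.

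1. Replace each inclusion-maximal set $X_M$ with $|N_H(X_M)|\ge4$ by a big cell on $N_H(X_M)$. The fixed nodes are the roots and the nodes of big cells.
2. Regard the remaining edges of $H$ as 2-cells. For $j=0,1,2,3$ in turn, replace each maximal $j$-flap by a $j$-cell.

We keep one 0-cell, and one 1-cell at every node, possibly empty. Isolated vertices that are not fixed and edges inside $A$ go to the 0-cell. An edge between $A$ and $H$ goes with its end in $H$, into the 1-cell if that end is a node. Thus each cell has a *content*: a subgraph of $G$ whose terminals are $A$ and the nodes of the cell. We call $G$ an *atom* if it is the content of a single cell whose nodes are exactly $S$.

The *color* of a small cell is the type of its content. The color of a big cell is that type together with the type of the cell's own context. This context is $H\cup O$ without the inner vertices of the cell, with the nodes of the cell as terminals.

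There are finitely many colors. For each color of a $K_t$-minor-free atom we fix a representative atom. A *frame* is a hypergraph of the above form with such colors. Its *realization* $|F|$ is obtained by substituting the representatives. A frame is *valid* if:

- **(V1)** it is 3-reduced;
- **(V2)** the nodes of each big cell are joined to $S$ by disjoint paths in $|F|-A$, and the cell's context has the type named in its color;
- **(V3)** $(|F|-A)\cup O$ has no model of $\Lambda_w$ with a node in every row.

**Lemma 3.2.** *Fix $S$, $A$, $O$, and a type $\tau$ of $K_t$-minor-free graphs. Taking the frame is a bijection between the graphs of type $\tau$ and the valid frames whose realization has type $\tau$, with an atom of the right color chosen for each cell.*

The next lemma chooses the apices so that the cells have fewer terminals than the graph.

**Lemma 3.3.** *Let $G$ be $K_t$-minor-free with a set $S$ of exactly $s$ terminals. There are integers $\mu(G,A)$, for $A\subseteq V(G)$ with $|A|\le z$, such that:*

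1. *$\sum_A\mu(G,A)=1$;*
2. *$\mu(G,A)$ depends only on the type of $G$ with terminals $S\cup A$, and on which terminals belong to $S$ and to $A$;*
3. *if $\mu(G,A)\ne0$, then in the frame of $G$ with roots $S\setminus A$, apices $A$, and empty context, every cell has at most $4z$ nodes.*

### 3.2 Setup for the counting algorithm

We use three counter functions. The first two are generating functions, exponential in a variable $x$ for inner vertices and ordinary in a variable $y$ for edges.

1. $\mathrm{tot}_\tau$ counts the graphs of type $\tau$.
2. $\mathrm{atom}_\gamma$ counts the atoms of color $\gamma$.
3. For fixed $S,A,O$, let $\mathrm{fr}_\tau=\sum_F |\mathrm{Aut}(F)|^{-1}\prod_c\xi_{\gamma(c)}$. The sum is over the isomorphism classes of valid frames whose realization has type $\tau$, and the product is over their cells. There is one variable $\xi_\gamma$ for each color, up to renaming nodes.

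Only types of $K_t$-minor-free graphs are used for $\tau$.

**Theorem 3.4.** *The terms of $\mathrm{fr}_\tau$ of degree at most $N$ can be computed in time polynomial in $N$.*

### 3.3 Recurrences for the counting algorithm

By Lemma 3.2,
$$\mathrm{tot}_\tau=\mathrm{fr}_\tau\big|_{\xi_\gamma=\mathrm{atom}_\gamma},\tag{1}$$
with an additional factor $x$ for each node that is not a root. The number of nodes is the number of 1-cells, so it is recorded by $\mathrm{fr}_\tau$. We use (1) in two ways.

**Totals.** Consider graphs with $k\le5z$ terminals and $n$ inner vertices. If $n<s-k$, use brute force. Otherwise turn the $s-k$ smallest inner vertices into terminals. By Lemma 3.3, we may count pairs $(G,A)$ with weight $\mu(G,A)$. There are boundedly many choices for $A\cap S$, for $|A|$, and for the type with terminals $S\cup A$. A binomial coefficient accounts for the labels of $A\setminus S$. For each choice of nonzero weight we apply (1). The atoms that occur have at most $4z$ nodes, at most $5z$ terminals, and fewer than $n$ inner vertices.

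**Atoms.** Consider a color $\gamma$ with $j\le4z$ nodes and type $\tau$. Apply (1) with these nodes as roots and with the context named by $\gamma$, or the empty context if $j\le3$. One frame contributes exactly $\mathrm{atom}_\gamma$, so $\mathrm{atom}_\gamma$ is $\mathrm{tot}_\tau$ minus the contribution of the other frames. Their cells have at most $\max(3,j)$ nodes. Each of their atoms comes strictly earlier than the graph being counted, in the lexicographic order on the numbers of inner vertices, edges, and nodes.

### 3.4 Proof of Theorem 1.1

For $n'=0,1,\dots,n$, compute the totals with $n'$ inner vertices and then the atoms with $n'$ inner vertices. A graph with $n$ vertices and $m$ edges has a frame with $O(n+m)$ cells, so Theorem 3.4 supplies all the terms needed. The type of a graph without terminals determines whether it belongs to $\mathcal G$. Summing over the appropriate types gives the answer. ∎

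## 4 Proofs of Lemmas 3.2 and 3.3

We use the standard inequalities
$$|\partial(Y\cap Z)|+|\partial(Y\cup Z)|\le|\partial Y|+|\partial Z|,\qquad |\partial(Y\setminus Z)|+|\partial(Z\setminus Y)|\le|\partial Y|+|\partial Z|.$$
They also hold for neighborhoods of vertex sets, with $Y\setminus N[Z]$ and $Z\setminus N[Y]$ in the second.

### 4.1 Flaps

A *$j$-network* is a $(j-1)$-reduced hypergraph with $j$ fixed nodes whose 2-cells and 3-cells together form a $j$-flap.

**Lemma 4.1.** *The maximal $j$-flaps of a $(j-1)$-reduced hypergraph are disjoint $j$-networks, and replacing them by $j$-cells gives a $j$-reduced hypergraph. Conversely, substituting $j$-networks for the $j$-cells of a $j$-reduced hypergraph gives a $(j-1)$-reduced hypergraph whose maximal $j$-flaps are these networks.*

*Proof.* For $j=0,1$ this is the removal of components without fixed nodes and of pieces hanging at one node, where we allow empty networks. Let $j\in\{2,3\}$.

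Suppose two $j$-flaps $Y,Z$ share a cell. If $|\partial(Y\cap Z)|\ge j$, then $|\partial(Y\cup Z)|=j$, and (i) and (ii) pass to the union. Otherwise $j=3$ and $Y\cap Z$ is a single 2-cell. By (i), one of its ends is not in $\partial Y$. That end lies in $\partial Z$ and violates (ii) for $Z$. So the union of two intersecting $j$-flaps is a $j$-flap, and the maximal ones are disjoint. Each flap of the new hypergraph expands to a flap of the old one, so the new hypergraph is $j$-reduced.

For the converse, substitute one network $X$ at a time, and suppose $|\partial Y|<j$ afterwards. If $Y$ is nested with or disjoint from $X$, it comes from $X$ or from the old hypergraph, and so is allowed.

Otherwise $|\partial(X\cup Y)|\ge j$, which gives $|\partial(X\cap Y)|<j$. Hence $j=3$ and $X\cap Y$ is a single 2-cell. By (i) and (ii), $|\partial(X\setminus Y)|\ge4$. Since $|\partial(Y\setminus X)|\ge2$, this contradicts the second inequality.

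Finally, a maximal $j$-flap contains every network that it meets. It therefore comes from a $j$-flap of the $j$-reduced hypergraph, which is a single cell. ∎

### 4.2 Proof of Lemma 3.2

We have $|N(X_M)|\le s$ and $w>2s$. So if $M$ lies in two sets with neighborhoods of size at most $s$, it lies in their intersection. The first inequality then shows that $X_M$ is unique. It is also connected, by minimality.

Let $M'$ be another witness. If $M$ lies in $X_{M'}$, then $|N(X_M\cup X_{M'})|\ge|N(X_{M'})|$. Hence $|N(X_M\cap X_{M'})|\le|N(X_M)|$, and so $X_M\subseteq X_{M'}$. If neither witness lies in the other's set, then the second inequality and minimality give $X_M\cap N[X_{M'}]=\emptyset$. Thus the maximal sets are disjoint and nonadjacent, and Step 1 is well defined. Step 2 is well defined by Lemma 4.1.

Substituting atoms of the same colors does not change types. In particular, it does not affect (V2). Nor does it affect (V3), as one sees by adding a rigid terminal adjacent to all nodes. Whether a graph is an atom depends only on the type of its context, since replacing the part of a witness in the context does not change which of its rows lie inside the graph. Also, (V3) says exactly that every witness lies in the set of inner vertices of one cell.

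*The frame of a graph is valid.* Lemma 4.1 gives (V1). Menger's theorem and the choice of $X_M$ give (V2). The content of each cell is an atom, because the construction makes the same steps when applied to that content.

For (V3), suppose $M$ does not lie in a big cell. Then it lies in a maximal set $X_{M'}$ with at most three neighbors, which contains no fixed node. So $M$ lies in the interior of a set $Y$ of edges with $|\partial Y|\le3$. At each stage $j\le2$, we can add to $Y$ the maximal $j$-flaps that it meets without increasing $|\partial Y|$.

Hence, unless $M$ already lies in a cell, such a set $Y$ exists at stage 3. Choose it minimal. If it violated (i) or (ii), we could remove a 2-cell from it. So $Y$ is a 3-flap, and $M$ lies in a cell.

*Substituting atoms into a valid frame gives a graph with that frame.* Let $X$ be the set of inner vertices of a big cell. By (V2), $|N(X\cup Y)|\ge|N(X)|$ for every $Y\subseteq V(H)\setminus S$. Therefore
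$$|N(X\cap Y)|\le|N(Y)|.\tag{2}$$
It follows that $X_M\subseteq X$ for every witness $M$ lying in $X$. Equality holds for some $M$, because the cell contains an atom.

By (V3), every witness that lies in no big cell lies in a small cell. Its set $X_M$ has at most three neighbors, so by (V2) it contains no big cell. Thus Step 1 returns exactly the given big cells. Lemma 4.1, applied for $j=3,2,1,0$, shows that Step 2 returns the given small cells. ∎

### 4.3 Proof of Lemma 3.3

Call a model of an apex grid *anchored* if it lies in no set $X$ that avoids $S$ and has $|N(X)|\le4z$. Fix $p$ large in terms of $z$ and $p_0$. Let $A^*$ be the set of vertices $v$ for which $G$ has an anchored model of $\Lambda_p$ with apex $\{v\}$.

*We have $|A^*|\le z$.* Take the decomposition of Theorem 2.1(c). A model of $\Lambda_p$ lies on exactly one side of each adhesion set, so it points to a unique bag. All anchored models point to the same bag. Otherwise an adhesion set separates two of them, and one of its sides contains at most $3z$ vertices of $S$. Removing $S$ from that side gives a set with at most $4z$ neighbors in which one of the models lies.

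Let $Z$ be the set deleted from the torso of this bag, and consider an anchored model with apex $\{v\}$. Merge its grid into blocks of size $(z+1)\times(z+1)$. Each block meets the bag, since otherwise a whole row would lie beyond an adhesion set. The vertex $v$ is in the bag, since otherwise all blocks would meet one adhesion set. Restricting the blocks to the bag therefore gives a large apex grid in the torso. If $v\notin Z$, then a model of $\Lambda_{p_0}$ survives the deletion of $Z$, a contradiction. So $A^*\subseteq Z$.

Let $P(A)=1$ if $G-A$, with terminals $S\setminus A$, has no anchored model of $\Lambda_w$. Otherwise let $P(A)=0$.

*We have $P(A^*)=1$ for large $w$.* Suppose $M$ is an anchored model in $G-A^*$, and take a wall along its grid. No proper subwall is flat, because the apex of $M$ connects its interior to the rest of the wall. So Lemma 2.3 gives a model $M'$ of $\Lambda_p$ whose apex is a single vertex outside $A^*$.

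Every row of $M'$ meets more than $4z$ columns of $M$. Hence, if $M'$ lies in a set with at most $4z$ neighbors, so does $M$. Thus $M'$ is anchored in $G$, contrary to the definition of $A^*$.

Now define
$$\mu(G,A)=[A\subseteq A^*]\sum_{A'\subseteq A}(-1)^{|A\setminus A'|}P(A').$$
Möbius inversion gives $\sum_A\mu(G,A)=P(A^*)=1$. If $\mu(G,A)\ne0$, then $P(A')=1$ for some $A'\subseteq A$, and hence $P(A)=1$. This is statement 3.

For statement 2, an anchored model in a minor lifts to an anchored model in the graph. By Theorem 2.1(b), each of the properties $v\in A^*$ and $P(A')=0$ is therefore witnessed by one of finitely many patterns. Here a rigid terminal is encoded by labeling its neighbors. We choose $h$ larger than all these patterns. ∎

## 5 Proof of Theorem 3.4 (counting frames)

Fix $S,A,O,\tau$. We add to $A$ a terminal that is joined to every node through its 1-cell. Then (V3) is a property of the folio.

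### 5.1 Planar walls

The *shadow* of a frame is obtained from $|F|-A$ by emptying the 0-cell and the 1-cells, replacing each 2-cell by an edge, and replacing each 3-cell by a claw. It is a minor of $|F|$. We call a cell *plain* if its content is such an empty graph, edge, or claw. Every small cell has the plain one as a minor.

**Lemma 5.1.** *The representative of a big cell is nonplanar, even after deleting $A$. Moreover, there is a minor-closed class $\mathcal P$ with the following properties.*

- *It contains all planar graphs and the shadows of all frames counted by $\mathrm{fr}_\tau$.*
- *For every $r$, every large enough wall in a graph of $\mathcal P$ has an $r$-subwall with planar compass.*

*Proof.* Let $X=X_M$ be the set of inner vertices of a big representative. At most $s$ rows and $s$ columns of $M$ meet the nodes of the cell, so a large subgrid has all its rows and columns inside $X$. The apex of $M$ meets $N[X]$ in at most $s$ connected parts. By Observation 2.2, one part is adjacent to all blocks of a large array. So the representative has a $K_5$ model in which four branch sets each meet four rows contained in $X$.

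Let $\mathcal P$ consist of the planar graphs and the minors of the stated shadows. A wall in a minor lifts to a wall in the graph. A planar compass there yields a planar compass, one ring smaller, in the minor. So it suffices to consider a wall in a shadow.

Cells have bounded size, so (V3) excludes very large apex grids. By Lemma 2.3 there is a large flat subwall, and we may assume that its compass contains no root. We consider only the pieces near a smaller central subwall. Each is cut off from the roots by at most three vertices.

No big cell meets these pieces. If one did, its $K_5$ model would lie in the flat compass. Since $K_5$ is 4-connected and nonplanar, two of its branch sets would lie in the interior $Y$ of a single piece. Then a row of $M$ lies in $X\cap Y$. But $|N(X\cap Y)|\le3$ by (2), contrary to $X=X_M$.

It remains to draw each piece in its disc. If one of its cut vertices is the middle of a claw, move it to a node by adding or removing one edge of the claw. The piece is now a set $Y$ of small cells with $|\partial Y|\le3$. If $Y$ is more than one cell, then it is not a flap. So it has a 2-cell that joins two boundary nodes or is the only cell of $Y$ at a boundary node. Remove that cell, draw the rest by induction, and put the cell back next to the rim. ∎

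### 5.2 Charts and refillings

Let $L$ be a set of nodes that are not fixed. Consider the part of the shadow formed by $L$ and by the small cells all of whose nodes are in $L$. The other edges at $L$ are *stubs*.

A *chart* on $L$ is a ribbon structure on this part. That is, the vertices are thickened to discs and the edges to bands, with the stubs ending on the boundary, up to homeomorphisms that fix the graph. We cap every boundary circle that has no stub with a disc. The resulting connected surfaces are the *patches*. We write $a\le b$ if chart $a$ is a restriction of chart $b$, and $|a|$ for the number of nodes of $a$.

The *palette* of a patch is the set of colors of the small cells in it. The color of a 3-cell is read in the cyclic order given by a local orientation, which may be transported along any path in the patch. In particular, the palette of a nonorientable patch is closed under reflection.

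A *refilling* replaces the hypergraph in each patch by any hypergraph that is cellularly embedded in the same surface and has the same stubs. Its cells must be plain or have colors from the palette. If $a\le b$, then every refilling of $a$ is a refilling of $b$.

Fix $h'\ge h$ larger than the excluded minors of $\mathcal P$. The *profile* of a frame consists of the $h'$-folios of the following graphs:

- the realization;
- the shadow;
- for each big cell, the realization with the inner vertices of that cell deleted and its nodes made terminals.

The profile of a chart is the union of the profiles of its refillings.

**Lemma 5.2.** *There is $r$ with the following property. Suppose that a part of a frame without fixed nodes is drawn in a disc $\Delta$, is attached to the rest only along the rim, and contains a wall with $r$ rings. Let $\Gamma$ be a set of oriented colors that includes those of all non-plain cells in $\Delta$. Suppose every color of $\Gamma$ occurs in every ring, on a cell whose nodes are joined to the perimeter by disjoint paths. Then redrawing the center, with plain cells and colors from $\Gamma$, adds nothing to the profile.*

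*Proof.* Take a minimal model of a pattern after the redrawing. Call a small cell *active* if it contains a whole branch set in its interior, represents an edge of the pattern, or has an edge ending in $A$ that the model uses. The number of active cells is at most a constant $K$. In any other small cell the model only connects some of the nodes to each other, so the model survives if that cell is made plain.

Choose a wide annulus of rings with no active cell. Let $\Delta'$ be the disc bounded by a cycle of the wall running along its middle. In the original frame, select $K$ cells of each color of $\Gamma$ in the part of the annulus inside $\Delta'$, far from each other and from the edges of that part. Make all other cells in $\Delta'$ and in the annulus plain. This gives a minor $F'$ of the original.

Surround each selected cell by a disc bounded by a cycle of the wall. Take these discs large enough that every other point of $\Delta'$ is in the center of a wall whose compass is entirely plain and to which Theorem 2.1(e) applies. We may then add to $F'$ any graph drawn in $\Delta'$ outside the discs, turning crossings into vertices. Adding it a small part at a time shows that the folios do not change.

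Now move the part of the model inside $\Delta'$ by an isotopy that fixes the rim. Send each active cell to the disc of a different selected cell with the same oriented color, entering through its disjoint paths, and avoid the other discs. Adding this drawing to $F'$ produces a model of the pattern. ∎

A *standard refilling* is obtained as follows. Triangulate each patch so that every stub ends at its own boundary vertex. Subdivide each triangle into a triangular grid of a large constant size, and distribute all colors of the palette densely over this grid.

**Lemma 5.3.** *Every standard refilling has the profile of the chart.*

*Proof.* Outside a narrow strip along the boundary, every point of a patch is in the center of a wall as in Lemma 5.2. Push any other refilling off the strip, and join it to the stubs by disjoint paths of the grid. Then superimpose it on the standard refilling, a small part at a time. By Lemma 5.2 this adds nothing to the profile, and the result contains the other refilling as a minor. ∎

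Put $f(a)=1$ if a standard refilling of $a$ has realization of type $\tau$, satisfies (V2) and (V3), and has its shadow in $\mathcal P$. Otherwise put $f(a)=0$. This value depends only on the profile. For a 3-reduced frame, $f(\emptyset)$ indicates whether the frame is counted by $\mathrm{fr}_\tau$.

The restrictions of a chart correspond to the subsets of its nodes. Hence
$$f(\emptyset)=\sum_a\ \sum_{b\ge a}(-1)^{|b|-|a|}f(b).\tag{3}$$

### 5.3 Wide charts cancel

In the shadow of a refilling, *mark* the vertices outside the patches and the nodes that carry stubs. A chart is *$R$-wide* if the shadow of some refilling has a model of the $R\times R$ grid with a marked vertex in every branch set. As in Lemma 5.3, this can be tested on a fine enough standard refilling, with an extra terminal adjacent to the marked vertices.

**Lemma 5.4.** *There is $R$ such that, in every 3-reduced frame, the inner sum in (3) is zero for each $R$-wide chart $a$.*

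*Proof.* If some refilling of $a$ has its shadow outside $\mathcal P$, then all terms are zero. So assume otherwise.

Since the frame is 3-reduced, every patch has at least two stubs, and a patch with exactly two is a single node or a single 2-cell. Let $F^*$ be a fine standard refilling of $a$, except that each patch with two stubs is refilled by a path carrying its colors. Only one path can pass through such a patch, so $F^*$ still has a large marked grid. The charts $b\ge a$ of $F^*$ correspond to those of the original frame, with the same values $f(b)$.

Any part of the shadow of $F^*$ that is cut off from the fixed nodes by at most two vertices is a path. Indeed, such a cut does not split a triangulated patch, so it corresponds to a set of cells of the original frame with at most two boundary nodes. There are two consequences for a planar compass without fixed nodes. By Whitney's theorem, its drawing is unique up to reflection. By Menger's theorem, the nodes of each of its cells are joined to the perimeter by disjoint paths.

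By Lemma 5.1, $F^*$ has a huge wall $W$ with planar compass in which every brick surrounds a marked vertex. We may assume that the compass has no fixed nodes, since there are few roots and big cells are nonplanar. Draw it in the plane.

By Observation 2.2, it contains a large array of far-apart walls $W_1,W_2,\dots$, whose bricks are blocks of bricks of $W$, such that:

- each $W_i$ has as many rings as Lemma 5.2 requires;
- all bricks of $W_i$ contain the same set of oriented colors;
- the middle brick of $W_i$ contains a node $u_i$ that is not in $a$.

The last point holds because every marked vertex there is within distance two of a node outside $a$. Let $\Delta_i$ be the disc bounded by $W_i$. Say that $b\ge a$ *agrees with* $\Delta_i$ if, on its nodes in $\Delta_i$, it is the chart given by the drawing.

*Claim 1. If $f(b)=1$, then $b$ agrees with some $\Delta_i$.*

Thicken the nodes and cells that $b$ adds to $a$ into triangulated discs and bands. This gives a refilling of $b$, so its shadow is in $\mathcal P$. Coarsen $W$ so that each brick has one $\Delta_i$ well inside it, and lift this wall to the refilling. Some subwall has a planar compass, which contains the thickening of some $\Delta_i$.

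A triangulated piece of surface can be drawn in the plane only as it lies in the surface. So contracting the thickened parts gives a plane drawing around $\Delta_i$ that follows $b$. By uniqueness it is our drawing.

*Claim 2. Suppose $b$ agrees with $\Delta_i$ and does not contain $u_i$. Let $b'$ be the unique extension of $b$ to $u_i$ that still agrees with $\Delta_i$. Then $b$ and $b'$ have the same profile.*

The patches of $b'$ differ from those of $b$ only in the center of $W_i$. Let $\Gamma$ consist of the colors in $\Delta_i$ and the palettes of the patches of $b$ that meet the center. These palettes are read at every point of the center, with the orientation of $\Delta_i$. Some refilling of $b$ has every color of $\Gamma$ in every ring. Indeed, such a color either occurs in every brick already, or belongs to a patch that leaves $\Delta_i$ and so crosses every ring.

Add $\Gamma$ to the palette of each patch that meets the center. We show that this does not change the profile. Take a model in a refilling with the larger palettes, and make the inactive cells in the patches plain. If a patch meets the center, move its active cells there by an isotopy. If a patch avoids the center and is not contained in $\Delta_i$, move its active cells out of $\Delta_i$.

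All colors in $\Delta_i$ now belong to $\Gamma$. Outside the center, superimpose this refilling on $F^*$ and on the colored cells just placed in the rings. The model now lies in a redrawing of the center of a refilling of $b$. So Lemma 5.2 applies.

Enlarging the palettes may add mirror images to $\Gamma$, so we repeat until $\Gamma$ is stable. At that point the patch of $b'$ containing $u_i$ has its palette inside $\Gamma$. The same argument then applies to a model in a refilling of $b'$. This proves Claim 2.

Finally, for each $b$ that agrees with some $\Delta_i$, take the first such $i$ and add or remove $u_i$. This does not change which discs $b$ agrees with, so it is an involution. It reverses the sign and, by Claim 2, preserves $f$. All other terms vanish by Claim 1. ∎

### 5.4 Summing over layouts

A *layout* consists of a hypergraph with roots and big cells as in a frame, a chart on a node set $B$, a subset $L\subseteq B$, and labels from a fixed finite set. The nodes and cells in the patches of $L$ are *hidden*. They have no colors or labels of their own, but each patch of $L$ has a label. Everything else is *visible*.

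We regard a layout as a relational structure. Its elements are the nodes, the cells, the incidences, and the *flags*, which are the two sides of each incidence in the chart. The chart is given by the pairing of neighboring flags.

The weight of a layout is a product over its elements, divided by its number of automorphisms. A visible element has a weight determined by its label. Hidden nodes, 2-cells, and 3-cells have weights $\nu,\alpha,\beta$ determined by the label of their patch. All weights are power series in the $\xi_\gamma$, and those of nodes and cells have no constant term.

A property of layouts is *tame* if:

- it is definable in CMSO;
- it is unchanged by refilling the patches of $L$;
- it implies that all refillings of $B$ have shadows in $\mathcal P$, and that $L$ is not $R$-wide, for some constant $R$.

**Proposition 5.5.** *For $0\le j\le3$, the total weight of the $j$-reduced layouts with a given tame property can be computed up to degree $N$ in time polynomial in $N$.*

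We prove the case $j=0$ here, and the others in Section 5.5. We first need a version of the theorem of [23] in which weights may depend on degrees.

**Lemma 5.6.** *Fix a relational signature, an integer $k$, and a CMSO sentence. Let each element have a given weight that depends on its unary labels and its degree in each relation. The total weight of the structures on $[n]$ of treewidth at most $k$ that satisfy the sentence can be computed with polynomially many operations.*

*Proof.* Consider structures with at most $2k+4$ terminals. Call a nonempty set $U$ of at most $k+2$ inner elements *good* if, after deleting $U$ and the terminals, each component has at most $2k+4$ neighbors. If the treewidth is at most $k$ and there is an inner element, then a good set exists: take a balanced separator for the terminals, and add an inner element.

The *state* of a structure consists of:

- its logical type, of a rank large enough to express the sentence, the treewidth bound, and goodness;
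- the degrees of its terminals;
- for each logical type, the number of tuples of at most $k+2$ inner elements that give this type when made terminals.

There are polynomially many states. They compose under gluing and under making terminals inner. The state determines the number of good sets.

By induction on the number of inner elements, we compute the total weight of the pairs (structure, good set) in each state. To do so, make $U$ terminals and glue on the components one at a time, always taking the one with the smallest remaining label. Each component is a smaller instance. The weights of the elements of $U$ are applied at the end, when their degrees are known. Dividing by the number of good sets gives the total weight of the structures in that state. ∎

*Proof of Proposition 5.5 for $j=0$.* Every patch of $L$ has a stub. It has bounded Euler genus, since otherwise some refilling would contain a graph outside $\mathcal P$ as a minor. It has boundedly many boundary circles, since otherwise we could draw a large grid in it with one circle at each vertex, making $L$ wide.

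Form the *outline* of a layout as follows. Delete the hidden elements, and keep the cyclic order of the flags along each boundary circle. Add for each patch a *hub*, labeled by its surface and its label. Join the hub to the flags of its stubs, using a separate relation for each circle. Also distinguish one flag on each circle, coherently if the patch is orientable. The number of ways to order the circles and distinguish these flags depends only on the label and degrees of the hub, so we divide it out of the hub's weight.

The hub's weight is otherwise the total weight of all fillings of its patch. A filling is a connected embedded hypergraph with one distinguished face per circle, with the stubs inserted in the corners of these faces. Fillings are counted by Tutte's method [21, 2]: remove the incidences of the cell at the root corner, one at a time. No removal increases, in any component, the Euler genus plus the number of distinguished faces. The number of ways to undo a removal depends only on the degrees of the distinguished faces. So dynamic programming over the surface, these degrees, and the numbers of nodes, 2-cells, and 3-cells takes polynomial time.

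Outlines have bounded treewidth. Up to a constant factor, their treewidth is that of the following graph. Take the visible part of the shadow, add a cycle and the hub along the boundary of each patch of $L$, and add a cycle through the incidences around each node of $B\setminus L$. This graph is a minor of the shadow of a refilling of $B$, so it is in $\mathcal P$.

If its treewidth were large, it would have a large wall with planar compass. Contract each cycle around a node of $B\setminus L$ into that node. These contractions shrink disjoint stars. Each star meets only boundedly many rows and columns of the wall, so a large grid minor survives. The resulting graph is a minor of the shadow of a refilling of $L$. Its only unmarked vertices are the hubs, which are pairwise nonadjacent. Merging neighboring branch sets shows that $L$ is wide, a contradiction.

A tame property, as well as being 0-reduced, can be tested on any one filling of the patches. Such a filling can be built from the outline by a transduction. So these are CMSO properties of the outline. An outline that contributes in degree at most $N$ has $O(N)$ elements, and Lemma 5.6 completes the proof. ∎

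### 5.5 Removing the connectivity condition

We prove Proposition 5.5 for $j\ge1$, assuming it for $j-1$. In a $(j-1)$-reduced layout, call a $j$-flap *harmless* if it is a single visible $j$-cell, or if it consists of hidden cells and each of its cycles bounds a disc in a patch. Call all other $j$-flaps *harmful*.

**Allowing harmless flaps.** Suppose no flap is harmful. Then each maximal $j$-flap of hidden cells is a *plane network*: it is drawn in a disc that meets the rest of the hypergraph only in its $j$ boundary nodes, on the rim. For $j=1$ there is one such disc in each corner of the boundary node.

To see this, note that a disc bounded by a cycle of the flap contains no stub. By maximality, all cells in it belong to the flap, except perhaps a 2-cell joining two boundary nodes when $j=3$. Such a cell would cut off a flap that a $(j-1)$-reduced hypergraph cannot have. So would a boundary node at which the cells of the flap are not consecutive, when $j\ge2$.

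By Lemma 4.1, the $(j-1)$-reduced layouts without harmful flaps thus arise uniquely by substituting plane networks into the hidden part of $j$-reduced layouts. This substitution is a refilling, so it preserves the tame property.

Let $\Phi_j(\nu,\alpha,\beta)$ be the generating function of plane $j$-networks, with boundary nodes unweighted. Then $\Phi_1$ has constant term 1, and $\Phi_3=\beta+\cdots$. Also $\Phi_2=\alpha+c\beta+\cdots$ for a constant $c$. In the last two series the omitted terms have degree at least two. For each patch label we choose new weights as follows.

- If $j=3$, replace $\beta$ by the solution $\beta'$ of $\Phi_3(\nu,\alpha,\beta')=\beta$.
- If $j=2$, replace $\alpha$ by the solution $\alpha'$ of $\Phi_2(\nu,\alpha',\beta)=\alpha$.
- If $j=1$, solve $\alpha'\Phi_1^2=\alpha$ and $\beta'\Phi_1^3=\beta$, where $\Phi_1=\Phi_1(\nu,\alpha',\beta')$. Also divide the weight of each stub by $\Phi_1$.

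These equations can be solved degree by degree. With the new weights, the sum we want equals the sum over the $(j-1)$-reduced layouts that have the tame property and no harmful flap.

We still need to compute $\Phi_j$. Tutte's method gives $\Phi_1$. For $j=2,3$, attach a new root to each boundary node by a 2-cell. Take $B$ to be the set of all other nodes, and hide all of them except the $j$ boundary nodes. Distinguish one flag to fix the orientation. The plane $j$-networks are then the $(j-1)$-reduced layouts with a tame property, since all marked vertices are close to the outer face. So the induction hypothesis computes $\Phi_j$.

**Excluding harmful flaps.** For $D\subseteq L$, let $\chi(D)=1$ if no harmful flap has its boundary disjoint from $L\setminus D$, and let $\chi(D)=0$ otherwise. The indicator that we need is
$$\chi(L)=\sum_{D\subseteq L}\ \sum_{D'\subseteq D}(-1)^{|D\setminus D'|}\chi(D').\tag{4}$$

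We take $L\setminus D$ as the new hidden set, and record $D$ and $D'$ by labels. The elements that become visible keep their weights, and the new patches inherit the labels of the old ones.

A flap whose boundary is visible is a union of visible cells and entire new patches. Whether it is harmful depends only on the visible part and on the surfaces. So $\chi(D')$ is unchanged by refilling the new patches, and it is definable in CMSO. The same holds for the old tame property. It remains to prove that $L\setminus D$ is not $R'$-wide, for some constant $R'$, whenever the inner sum in (4) is nonzero. We may then add this condition to the property and apply the induction hypothesis.

If the inner sum is nonzero, then every $u\in D$ is on the boundary of a harmful flap $Y$ with visible boundary. Otherwise adding or removing $u$ in $D'$ would cancel the sum.

Since the layout is $(j-1)$-reduced, every component of $Y-\partial Y$ is incident with $u$. There is also a path from $u$ to a fixed node that avoids the cells of $Y$ and $\partial Y\setminus\{u\}$. Otherwise we could enlarge $Y$ to a forbidden flap with fewer than $j$ boundary nodes. Both facts survive refilling the new patches.

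Suppose some refilling of $L\setminus D$ has a huge marked grid. It is also a refilling of $L$, and $L$ is not $R$-wide. By Observation 2.2, a large subgrid contains no vertex that is marked for $L$. So this subgrid lies in a single patch of $L$.

That patch has bounded genus and boundedly many boundary circles. Hence a large wall in the subgrid is drawn in a disc of the patch [20]. A marked vertex in its middle is within distance two of some $u\in D$. Thus $u$ is surrounded by four disjoint cycles that bound discs in the patch, and one of them, $C$, avoids $\partial Y$.

The path from $u$ to a fixed node meets $C$, so $C$ is disjoint from $Y$. Every component of $Y-\partial Y$ is incident with $u$, so all of $Y$ lies inside $C$. Then $Y$ is harmless, a contradiction. This proves Proposition 5.5. ∎

### 5.6 Wrapping up the proof of Theorem 3.4

Sum (3) over all 3-reduced frames, with their weights. By Lemma 5.4 we may keep only the terms in which $a$ is not $R$-wide. A frame together with charts $a\le b$ gives a layout, where $B$ is the node set of $b$ and $L$ is that of $a$. The sign in (3) is a weight $-1$ on each node of $B\setminus L$.

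We record the palette $P$ of each patch of $a$ as labels on the flags of its stubs. We then sum over the colors of its hidden cells, by inclusion–exclusion over $P'\subseteq P$. In a nonorientable patch, mirror images are treated as one color. For each $P'$, the weights $\nu,\alpha,\beta$ are the sums of the variables of the allowed colors. The resulting sign is a parity condition, which CMSO can express, so we compute the positive and negative terms separately.

In (3) each chart has weight one, whereas layouts are weighted by the inverse of their number of automorphisms. A patch of $b$ has a nontrivial symmetry fixing the shadow only if all its vertices have degree two. In a 3-reduced frame these are exactly the patches with two stubs, and each has one such reflection. We restore the factor 2 by labeling one of the two stubs.

Finally, the property "$f(b)=1$ and $a$ is not $R$-wide" is tame. It is unchanged by refilling the patches of $a$ while keeping the recorded palettes. It implies the two required bounds. It is definable in CMSO because folios are, and because a standard refilling can be built from the layout by a transduction: cut the discs, bands, and caps into triangles, and subdivide these.

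Proposition 5.5 with $j=3$ therefore computes $\mathrm{fr}_\tau$ up to degree $N$ in polynomial time. This completes the proofs of Theorems 3.4 and 1.1. ∎

## 6 Conclusion

We have shown that the labeled graphs in any minor-closed class can be counted in polynomial time, by vertices and edges. The most natural remaining question is uniform sampling. Our sums have signs, so they cannot be read as a random generation procedure.

It would also be interesting to know whether the exponent can be made independent of the class, as it can for bounded treewidth [23], and whether unlabeled graphs can be counted in the same generality. The questions of [10] about forbidden subgraphs and induced subgraphs appear to need different ideas, since our cancellation depends on irrelevant vertices.
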